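# Local statistics of lozenge tilings up to the boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study uniformly random lozenge tilings, or equivalently nonintersecting paths, within a bounded number of steps of the boundary of a large domain. At a smooth boundary point where the limit shape has a liquid slope, we prove convergence to a determinantal process that depends only on this slope and on the microscopic shape of the boundary nearby. The boundary may be curved, may point in any direction, and need not be periodic on the lattice scale. The limit is the unique Gibbs measure of its slope in a rough half-plane. This extends the local statistics conjecture of Cohn, Kenyon and Propp, proved in the interior by Aggarwal, up to the boundary. In particular, the kernel found by Breuer and Duits for a staircase initial condition is universal.

## 1. Introduction

The local structure of random lozenge tilings is well understood away from the boundary. Cohn, Kenyon and Propp [CKP] showed that a uniformly random tiling of a large domain has a limit shape. They predicted that near an interior point the tiles follow the translation invariant Gibbs measure whose slope is the gradient of that shape. For lozenges this was proved by Aggarwal [A], following [G1, GP].

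During the first few steps from the boundary the picture is different, since the boundary has not yet been forgotten. Breuer and Duits [BD] computed the local limit for paths that start at equally spaced points and end at consecutive ones, and found a new family of kernels. Borodin and Kuan [BK] found the discrete Jacobi kernel at a wall, and Kenyon [K2] treated Temperleyan boundaries for dominoes. Each of these computations relies on a special boundary.

The general results known to us concern other regimes. In [G1, GP] the distance to the boundary tends to infinity. Laslier [L] showed that bounded changes of the boundary heights are not felt in the interior. The papers [AG, Hu] deal with sides along which the tiling is frozen apart from isolated points. Where the liquid region reaches the boundary of a general domain, we know of no earlier proof that a local limit exists.

In the present paper we prove that it exists and is universal. Only two things survive in the limit: the microscopic boundary near the point, and one number, the normal derivative of the limit shape. The difficulty particular to the boundary is that the heights there are pinned. An extra path entering from far away might be bound to the wall, and would then change the local statistics without changing the slope. We show that no microscopic shape of the wall allows this.

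No formula for the kernel is available in this generality. We study instead a column of the inverse Kasteleyn matrix with its source on the boundary, and write it as a plane wave times a complex amplitude. The amplitude is a sense-preserving map of the plane, so its argument obeys an exact maximum principle. Explicit barriers then bound this argument on the lattice scale, starting from macroscopic information alone. This bound gives enough regularity to prove a boundary Harnack principle, and uniqueness follows.

Several ingredients come from earlier work. The random walk of Section 3.4 is the T-graph walk of Kenyon and Sheffield [KS], used for lozenge tilings in [K3, BLR, L]. The amplitude is a version of the complex values of t-holomorphic functions in [CLR]. We also use Ahlfors' length–area method, and arguments for boundary estimates that go back to [CFMS, BB].

The results are stated in Section 2 and proved in Section 3.

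## 2. Statement of the results

### 2.1 Tilings and heights

Color the triangles of the triangular lattice white and black. Give each edge a type $j\in\{1,2,3\}$ according to its direction, and orient it so that white is on its left. A lozenge is a union of two adjacent triangles. It *crosses* their common edge and has the type of that edge. A *domain* is a tileable union of triangles bounded by a simple curve, either closed or bi-infinite. Domains *converge locally* if they eventually agree with the limit in every disc.

A *liquid slope* is a triple $p=(p_1,p_2,p_3)$ of positive numbers with sum one. The height function $h^p$ of a tiling increases along an edge of type $j$ by $p_j$ if the edge is not crossed, and by $p_j-1$ if it is. This is the usual height function minus the plane of slope $p$. Its boundary values do not depend on the tiling.

A measure on tilings is *Gibbs* if, given the lozenges outside a finite region, the tiling inside is uniform. We write $\mu_p$ for the ergodic translation invariant Gibbs measure of the plane with lozenge densities $p$ [KOS]. Convergence of measures means convergence of the probabilities of all finite patterns. Finally, $B(x,r)$ is the disc of radius $r$ around $x$, and $B_r=B(0,r)$.

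### 2.2 Half-plane domains

**Definition 2.1.** Let $t$ be the signed distance to a line. A domain $H$ is a *half-plane domain* if, for some $C$,
$$\{t>C\}\subset H\subset\{t>-C\},$$
and the points of $\partial H$ can be joined to $\{t=-C\}$ by curves of uniformly bounded diameter that avoid the interior of $H$. A liquid slope $p$ is *compatible* with $H$ if $h^p$ is bounded on $\partial H$.

The condition on curves excludes long overhangs. Compatibility fixes the tangential component of the slope, so the compatible slopes, if there are any, form an open segment. We normalize heights to vanish at a fixed vertex of $\partial H$.

**Theorem 2.2.** *Let $H$ be a half-plane domain and $p$ a compatible liquid slope. There is exactly one Gibbs measure $\mu_{H,p}$ on tilings of $H$ such that*
$$r^{-1}\max_{B_r}|h^p|\to0\quad\text{in probability as } r\to\infty.\tag{2.1}$$
*This measure is extremal and determinantal. For some $c>0$, the probability of a fixed pattern placed at depth $t$ differs from its probability under $\mu_p$ by $O(t^{-c})$.*

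Our main result says that flatness on a single large scale forces convergence to $\mu_{H,p}$.

**Theorem 2.3.** *Let $H$ and $p$ be as above. Let $\mathbb P_n$ be Gibbs measures on domains $D_n$ that converge locally to $H$. Suppose that there are $R_n\to\infty$, $\varepsilon_n\to0$ and $C$ such that*

1. *$|t(y)|+|h^p(y)|\le C+\varepsilon_n|y|^2/R_n$ for all vertices $y\in\partial D_n\cap B_{R_n}$;*
2. *$\mathbb P_n\big(\max_{B_{R_n}}|h^p|\le\varepsilon_nR_n\big)\to1$.*

*Then $\mathbb P_n\to\mu_{H,p}$.*

### 2.3 General domains

Let $D_N$ be finite domains such that $N^{-1}D_N$ approximates a Jordan domain $\Omega$. Suppose that for a uniformly random tiling, $N^{-1}h^p(Nz)$ converges uniformly in probability to a function $u$. By [CKP] this holds whenever the boundary data converge.

**Theorem 2.4.** *Let $z_0\in\partial\Omega$ and let $p$ be a liquid slope. Assume the following.*

1. *Near $z_0$, the curve $\partial\Omega$ and the function $u|_{\partial\Omega}$ are $C^2$. For each vertex $y\in\partial D_N$ with $y/N$ near $z_0$ there is $z\in\partial\Omega$ with $|y-Nz|+|h^p(y)-Nu(z)|\le C$.*
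2. *The limit shape has slope $p$ at $z_0$, that is, $u(z)-u(z_0)=o(|z-z_0|)$.*

*Let $v_N$ be vertices at bounded distance from $Nz_0$. Along any subsequence for which $D_N-v_N$ converges locally to a half-plane domain $H$, the slope $p$ is compatible with $H$, and the uniform tiling seen from $v_N$ converges to $\mu_{H,p}$.*

**Remark 2.5.** The subsequence serves only to fix the microscopic boundary, which in general varies with $N$. Assumption 2 is the boundary version of being at a liquid point. It holds for some $p$ whenever the gradient of the limit shape stays in a compact set of liquid slopes near $z_0$. This follows from boundary regularity for uniformly elliptic equations [GT, Theorem 9.31].

**Remark 2.6.** We do not treat frozen slopes, or boundaries that deviate from smooth data by unbounded amounts.

### 2.4 The staircase

Fix $k\ge2$. Let $H_k$ be the half-plane to the right of a vertical lattice line, with every $k$-th triangle resting on that line removed. As in [BD], tilings of $H_k$ correspond to nonintersecting paths that start from $k\mathbb Z$ and alternate unit steps to the right with upward jumps. Let lozenges of type 1 carry the steps and those of type 2 carry the jumps. Then $p$ is compatible with $H_k$ exactly when $p_1=1/k$.

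**Proposition 2.7.** *Let $p_1=1/k$, $\gamma=\sin\pi p_2/\sin\pi p_3$ and $\omega=e^{2\pi i/k}$. Under $\mu_{H_k,p}$, the positions $x$ of the paths after $s$ steps form the determinantal process of [BD] with kernel*
$$-\frac{\mathbf 1_{s_1>s_2}}{2\pi i}\oint_0\frac{(1-\gamma z)^{s_2-s_1}\,dz}{z^{x_1-x_2+1}}+\sum_{l=0}^{k-1}\frac{\omega^{-lx_1}}{2\pi i}\int_{e^{-\pi i/k}}^{e^{\pi i/k}}\frac{(1-\gamma z)^{s_2}}{(1-\omega^l\gamma z)^{s_1}}\frac{dz}{z^{x_1-x_2+1}}.\tag{2.2}$$
*The second contour lies in the sector $|\arg z|\le\pi/k$ and meets the real axis in $(0,1/\gamma)$.*

By Theorem 2.4, the kernel (2.2) therefore appears at every liquid point of a staircase boundary, whatever the final positions of the paths and whatever the rest of the domain.

## 3. Proofs

### 3.1 Preliminaries

We fix $H$ and $p$ and write $h=h^p$. Constants $C,c>0$ depend only on $H$, $p$ and the constant in Theorem 2.3. A point is *deep* if $t$ exceeds a large constant.

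**Coordinates.** Label vertices, white triangles and black triangles by the points $x\in\mathbb Z^3$ with $x_1+x_2+x_3=-1,0,1$ respectively. A white triangle $w$ has vertices $w-e_j$, and meets the black triangle $w+e_j$ along an edge of type $j$.

We redraw the lattice linearly in $\mathbb C$ so that $t$ is the imaginary part and the edges of type $j$ are the vectors $a_j$. Here $a_1,a_2,a_3$ run counterclockwise around a triangle whose angle opposite $a_j$ is $\pi p_j$. This changes our hypotheses only by constants. The vertex or center labelled $x$ lies at $\zeta(x)=\sum c_jx_j$, where $\sum c_j=0$ and $a_j=c_{j+1}-c_{j-1}$. We identify $x$ with $\zeta(x)$. Direct computation gives
$$\sum a_j=\sum a_jc_j=0,\qquad \sum\frac{x_j^2}{a_j}=-\frac{\zeta(x)^2}{a_1a_2a_3}\quad\text{if }\sum x_j=0.\tag{3.1}$$

**Null functions.** Let $K(w,b)=1$ for adjacent triangles and $0$ otherwise. A real function $F$ on the black triangles of a region, extended by zero, is *null* at $w$ if $KF(w)=0$. Null functions $G$ on white triangles are defined likewise. Rotation by $\pi$ exchanges the colors, so each statement has a mirror image, which we use freely. The plane waves $F_0(x)=\prod a_j^{x_j}$ and $G_0=1/F_0$ are complex null functions.

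If $F$ and $G$ are null in a simply connected region, there is a function $\int FG$ on the vertices whose increment along the edge between $w$ and $b$ is $F(b)G(w)$. It is constant along $\partial H$, and we take it to vanish there.

We use the following standard facts [K1, KOS]. For a finite union of lozenges taken from a tiling of a domain, $|\det K|$ is the number of tilings. The probability of a set of lozenges $w_ib_i$ is $\det K^{-1}(b_i,w_l)$. The same formula holds for $\mu_p$ with an inverse $A_p$ of $K$ on the plane, which satisfies
$$|A_p(b,w)|\le\frac{C|F_0(b)G_0(w)|}{1+|b-w|}.\tag{3.2}$$

**Flat regions.** Let $S_R=B_R\cap\{t>0\}$ and $E(y)=1+\varepsilon|y|^2/R$. Let $X\subset B_R$ be a union of lozenges from a tiling of a domain, such that the complement of its interior is connected. We call $X$ *$(R,\varepsilon)$-flat* if its boundary vertices satisfy
$$|h(y)|+\operatorname{dist}(y,\partial S_R)\le CE(y).\tag{3.3}$$
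We may assume $\varepsilon R\ge1$. The theorems will follow from the next statement.

**Proposition 3.1.** *Let $X_n$ be $(R_n,\varepsilon_n)$-flat and converge locally to $H$, where $R_n\to\infty$ and $\varepsilon_n\to0$. Then the uniform measures on tilings of $X_n$ converge to a determinantal measure that depends only on $H$ and $p$. Its local statistics at depth $t$ are within $O(t^{-c})$ of those of $\mu_p$.*

**Removing forced edges.** Give edges of type $j$ the length $p_j$. A directed path between boundary vertices is *tight* if its length equals the height difference of its endpoints. An edge of $X$ is crossed by no tiling if and only if it lies on a tight path (compare [F]).

Indeed, tight paths are clearly never crossed. Conversely, suppose $v\to v'$ is never crossed, and fix a tiling. Let $S$ be the set of vertices reachable from $v'$ along uncrossed directed edges, with jumps between boundary vertices allowed. If $v\notin S$, lowering $h$ by one on $S$ gives a tiling that crosses the edge. So $v\in S$. Since $h$ increases along uncrossed edges, the route from $v'$ to $v$ uses a jump. This produces a tight path through the edge.

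Tight paths thus cut $X$ into simply connected *pieces*, which are tiled independently. (A vertex visited twice by the boundary of a piece is counted twice.) By (3.3), a tight path through $y$ has length $O(E(y))$. Hence each piece satisfies (3.3) with a larger constant. Moreover, in any fixed disc the tight paths of $X_n$ are eventually those of $H$.

The tight paths of $H$ have bounded length. They leave a main piece, which contains all deep points and has no long overhangs. The other pieces have bounded size: otherwise a boundary point lying above the middle of a long piece could not be joined to $\{t=-C\}$ by a short curve. It therefore suffices to prove Proposition 3.1 for the main pieces.

In Sections 3.1–3.5 we now let $H$ and $D=D_n$ denote the main pieces of $H$ and $X_n$. The dual graph of $D$ is connected and each of its edges lies in a perfect matching. By [LP, Section 4.1] it is 2-connected, and it has a perfect matching after any one white and any one black vertex are removed.

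The following lemma controls the boundary layer.

**Lemma 3.2.** *For every $M$ there is $M'$ such that, for any function $F$ on the black triangles of $H$ and any $b$ with $t(b)\le M$,*
$$|F(b)|\le M'\max\big\{|F(b')|,\ |KF(w)|\ :\ b',w\in B(b,M'),\ t(b')\ge M\big\}.$$

*Proof.* Let $d(x,y)$ be the directed distance in $H$. The extreme height functions are
$$h_{\max}(x)=\min_{y\in\partial H}\big(h(y)+d(y,x)\big),\qquad h_{\min}(x)=\max_{y\in\partial H}\big(h(y)-d(x,y)\big).$$
Take vertices $u_-$ and $u_+$ at depth about $M+2C$, far to the left and to the right of $b$. The values $h_{\max}(u_-)$ and $h_{\min}(u_+)$, and the lengths of the optimal paths, are bounded in terms of $M$. So if $u_\pm$ are far enough apart, the height function
$$\min\big(h_{\max},\ h_{\min}(u_+)+d(u_+,\cdot)\big)$$
equals $h_{\max}$ at $u_-$ and $h_{\min}$ at $u_+$. Its tiling crosses neither the optimal path from $\partial H$ to $u_-$ nor the one from $u_+$ to $\partial H$.

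Join $u_-$ to $u_+$ by uncrossed edges close to the straight segment. Close the curve outside the interior of $H$, by way of $\{t=-C\}$. Let $Y$ consist of the triangles of $H$ around which this curve has positive clockwise index. Then $Y$ is a union of lozenges of bounded size, and it contains $b$.

The two optimal paths are traversed in the direction of their edges, so crossing them from white to black does not lower the index. Hence every black triangle of $H\setminus Y$ adjacent to a white triangle of $Y$ has $t\ge M$. The restriction of $K$ to $Y$ is an invertible integer matrix of bounded size. Solving for $F$ on $Y$ proves the lemma. ∎

### 3.2 The amplitude of a null function

Let $(a;\sigma)_m$ be defined for $m\in\mathbb Z$ by $(a;\sigma)_0=1$ and $(a;\sigma)_{m+1}=(a+m\sigma)(a;\sigma)_m$. For complex $\kappa,\sigma$ put
$$\Phi(x)=\Phi_{\kappa,\sigma}(x)=\prod_j\big(a_j(1+\kappa c_j);\sigma\big)_{x_j}.$$
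Then $\Phi(w+e_j)=\Phi(w)\big(a_j(1+\kappa c_j)+\sigma w_j\big)$, so $\Phi$ is null by (3.1). Note that $\Phi_{0,0}=F_0$. We use $\Phi$ only where $|\kappa|+|\sigma||w|$ is small.

If $F$ is null at $w$, there is a unique $\lambda(w)\in\mathbb C$ with
$$F(w+e_j)=\operatorname{Re}\big(\lambda(w)\Phi(w+e_j)\big),\qquad j=1,2,3.$$
We call $\lambda$ the *amplitude* of $F$ relative to $\Phi$. For $\Phi=F_0$ we write $\lambda_F$, and we write $\lambda_G$ for its mirror image, defined using $G_0$.

The white centers are the nodes of a second triangular lattice. Each of its faces surrounds either a vertex (a *V-face*) or a black triangle (a *B-face*), and each of its edges borders one face of each kind. Extend $\lambda$ affinely to the faces. If $w$ and $w'$ are adjacent to $b$, then
$$\operatorname{Re}(\lambda\Phi(b))=F(b)\quad\text{on the segment } ww'.\tag{3.4}$$

Thus a B-face is mapped into a line. A V-face is mapped to a point or to a triangle whose sides have prescribed directions. For $\Phi=F_0$, the side of a V-face parallel to $a_j$ has $F_0(b)=\alpha/a_j$, with $\alpha$ independent of $j$. By (3.4), $\lambda_F$ is then complex affine on that face. By continuity, for every $\Phi$ the amplitude is constant or orientation preserving on each V-face.

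**Lemma 3.3.** *Let $U$ be a union of faces bounded by a simple curve. If $z\notin\lambda(\partial U)$ and $\lambda(\partial U)$ has winding number zero around $z$, then $z\notin\lambda(U)$. If $\lambda$ has no zeros in $U$, the same holds for $\log\lambda$. In particular, $\arg\lambda$ attains its extrema on $\partial U$.*

*Proof.* The winding number around a generic point counts the V-faces that cover it. So no nondegenerate image triangle meets a neighborhood of $z$. The image of a B-face is the union of the images of its sides. Hence if $z$ is a value, it is taken on an interior edge, and $\lambda\equiv z$ on the adjacent V-face. The set of nodes where $\lambda=z$ is then nonempty and closed under adjacency. It reaches $\partial U$, a contradiction. The proof for $\log\lambda$ is the same. ∎

**Lemma 3.4.** *For all $M,\delta>0$ there is $\eta>0$ with the following property. If $\lambda_F$ has no zeros in $B(w,r)$ and its argument varies there by at most $M$, then $|\lambda_F(w')/\lambda_F(w)-1|\le\delta$ for all nodes $w'\in B(w,\eta r)$.*

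*Proof.* Put $\lambda=\lambda_F/\lambda_F(w)$ and $\theta=\arg\lambda$, and use the spherical metric $|d\lambda|/(1+|\lambda|^2)$. Consider the lattice hexagon of radius $\rho$ around $w$. Let $\mathcal A(\rho)$ be the area of its image, counted with multiplicity, and $\mathcal L(\rho)$ the length of the image of its boundary. The area form is $\frac12d\big(\theta\,d(1+|\lambda|^2)^{-1}\big)$, and each segment has length at most $\pi$. Stokes' theorem therefore gives
$$\mathcal A(\rho)\le M\mathcal L(\rho)\le CM\rho.$$

The image $T$ of a V-face has a fixed shape. Let $s$ be its Euclidean diameter and $d=1+\operatorname{dist}(0,T)$. Its sides have spherical length at most $C\min(s,d)/d^2$, and its spherical area is at least $c(\min(s,d)/d^2)^2$. Since every edge borders a V-face, Cauchy–Schwarz gives
$$\mathcal L(\rho)^2\le C\rho\big(\mathcal A(\rho+1)-\mathcal A(\rho-1)\big).$$

Suppose that $\mathcal L(\rho)\ge\delta'$ whenever $\max(2,C\eta r)\le\rho\le cr$. For these $\rho$ we get
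$$\mathcal A(\rho+1)-\mathcal A(\rho-1)\ge c'\big(1+\mathcal A(\rho-1)^2\big)/\rho,$$
with $c'=c'(M,\delta')$. As $\mathcal A(\rho-1)\le CM\rho$, it follows that $\arctan\mathcal A(\rho+1)-\arctan\mathcal A(\rho-1)\ge c''/\rho$. Summing over $\rho$ gives a contradiction when $\eta$ is small, unless $B(w,\eta r)$ contains only the node $w$.

So the boundary of some hexagon surrounding $B(w,\eta r)$ is mapped into a spherical disc of radius $\delta'$. The winding number is constant on the complement of this disc. It is zero there, because the complement contains $0$ or $\infty$. By Lemma 3.3 the disc contains the image of the whole hexagon, including the point $1$. ∎

Amplitudes determine $\int FG$ on large scales. On an edge of type $j$,
$$F(b)G(w)=\tfrac12\operatorname{Re}(\lambda_F\lambda_Ga_j)+\tfrac12\operatorname{Re}\big(\lambda_F\overline{\lambda_G}\,F_0(b)\overline{G_0(w)}\big).$$
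Along a lattice line, the factor $F_0\overline{G_0}$ is multiplied by $e^{\pm2\pi ip_j}\ne1$ at each step, so its partial sums are bounded. Suppose that along a sequence the amplitudes, rescaled by $r\to\infty$ in space, converge locally uniformly to continuous functions $f$ and $g$. Then, up to additive constants,
$$r^{-1}\int FG\ \longrightarrow\ \tfrac12\operatorname{Re}\int fg\,dz.\tag{3.5}$$
Taking $F=\operatorname{Re}(\alpha F_0)$ with $\alpha=1,i$ shows that $g\,dz$ is closed. So $g$ is holomorphic, and so is $f$. Together with Lemma 3.4 this shows that zero-free amplitudes with bounded argument, once normalized at a point, have subsequential scaling limits that are zero-free and holomorphic.

### 3.3 A bound on the phase

Let $w_0$ be a white triangle with an edge on $\partial D$, and let $F=K^{-1}(\cdot,w_0)$. For the equation at $w_0$ only, assign the value $-1$ to the triangle across that edge. Then $F$ is null throughout $D$. Let $w_0,b_1,w_1,\dots,b_m,w_m=w_0$ be the outer cycle of the dual graph, taken counterclockwise. Let $U$ be the union of faces enclosed by the polygon $w_0w_1\cdots w_m$.

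**Lemma 3.5.** *If $\varepsilon$ is small, then $\lambda_F$ has no zeros in $U$. Moreover, for some constant $\theta_0$, its argument $\theta$ satisfies*
$$|\theta(w)-\theta_0|\le C(1+\sqrt\varepsilon\,|w|).$$

*Proof.* *Step 1: boundary signs.* Add an edge $w_0b_l$ to the dual graph, creating the face $w_0b_1\cdots b_l$. Kasteleyn's sign rule holds if the new edge has sign $(-1)^{l-1}$. Writing $Z$ for the number of tilings, we obtain
$$(-1)^{l-1}F(b_l)=Z(D-w_0-b_l)/Z(D)>0.\tag{3.6}$$
Since $F(b_m)$ is a probability, $m$ is odd.

Put $\nu_l=(-1)^{l-1}F_0(b_l)$. By (3.4), $\operatorname{Re}(\lambda_F\nu_l)>0$ on the segment $w_{l-1}w_l$. So $\theta$ stays within $\pi/2$ of $-\arg\nu_l$ along $\partial U$, if the increments of $\arg\nu_l$ are taken in $(-\pi,\pi)$.

*Step 2: the phase on the boundary.* Follow the outer cycle. Let $\tau$ be the number of left turns minus the number of right turns, and record $h$ at the boundary vertex on the right. At a given triangle, let $j$ be the type of the side that the cycle does not use. Away from $w_0$, the increments are as follows.

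| turn | $\pi^{-1}\arg\nu$ | $h$ |
|---|---|---|
| left at white | $p_j$ | $p_j$ |
| right at white | $-p_j$ | $0$ |
| left at black | $0$ | $-p_j$ |
| right at black | $0$ | $0$ |

The increments of $\pi^{-1}\arg\nu-h-\tau/6$ cancel when a turn is followed by the opposite turn. Over six left turns they add up to $\sum p_j-1=0$. So this quantity depends only on the direction of the current step.

Around the whole cycle $\tau$ increases by $6$, which contributes $\pi$ to $\arg\nu$. At $w_0$ the cycle turns left and the sign does not alternate, which contributes $-\pi$. Hence $\lambda_F(\partial U)$ has winding number zero around $0$. By Lemma 3.3, $\lambda_F$ has no zeros in $U$.

Next we bound $\tau$. By Hopf's secant argument, the total turning of a simple arc is the sum of its winding angles around its two endpoints. From a point $y$ of the cycle, draw the ray in the direction of the outer normal of $S_R$ at the nearest point of $\partial S_R$. By (3.3) and convexity, this ray meets the cycle only within distance $CE(y)$ of $y$. So it is crossed $O(E(y))$ times. Measuring $\tau$ from a point near the origin, we get $\tau(y)=O(E(y))$. With (3.3), this gives
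$$|\theta(y)-\theta_0|\le CE(y)\quad\text{on }\partial U.\tag{3.7}$$

*Step 3: barriers.* Let $\eta=\sqrt\varepsilon$. By the inverse function theorem there is $\kappa=\eta+O(\eta^2)$ such that $\sum_jw_j\arg(1+\kappa c_j)=\eta\,t(w)$ for all white $w$. Put $\sigma=-i\eta a_1a_2a_3/R$. Taylor expansion and (3.1) give, on $B_R$,
$$\arg\frac{\Phi_{\kappa,\sigma}(w)}{F_0(w)}=\eta W(w)+O\Big(1+\frac{\eta^2|w|^2}{R}\Big),\qquad W=\operatorname{Im}\zeta+\frac{\operatorname{Re}\zeta^2}{2R}.\tag{3.8}$$
The function $W$ is uniformly Lipschitz on $B_R$, and $W\ge|\zeta|^2/(2R)$ on $S_R$. So $W(y)\ge|y|^2/(2R)-CE(y)$ on $\partial U$.

Deform $F_0$ into $\Phi_{\kappa,\sigma}$ through $\Phi_{s\kappa,s\sigma}$, $0\le s\le1$. By (3.4) and (3.6), the amplitude never vanishes on $\partial U$. Its winding number thus stays zero, and it never vanishes in $U$. For adjacent $w$ and $b$, the nonzero number $\lambda(w)\Phi(b)$ keeps the real part $F(b)$, so its argument changes by less than $\pi$. The argument $\theta_+$ of the final amplitude is therefore
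$$\theta_+=\theta-\arg(\Phi_{\kappa,\sigma}/F_0)+O(1).$$

By (3.7) and (3.8), on $\partial U$ we have
$$\theta_+-\theta_0\le C+(C\eta^2-\eta/2)|y|^2/R\le C.$$
By Lemma 3.3 this bound holds throughout $U$. Using (3.8) again gives $\theta-\theta_0\le C(1+\eta|w|)$. Replacing $\eta$ by $-\eta$ gives the lower bound. ∎

Now return to the sequence $D_n$. Both colors rest on every sufficiently long arc of $\partial H$, since $h$ is bounded there. So we can choose white and black triangles $w_0$ and $b_0$ with edges on $\partial D_n$, both tending to infinity with $n$. Let $F_n$ and $G_n$ be real multiples of $K^{-1}(\cdot,w_0)$ and $K^{-1}(b_0,\cdot)$, with amplitudes of modulus one at fixed deep nodes.

Let $L_n\to\infty$ so slowly that three things hold in $B_{L_n}$:

- $D_n$ agrees with $H$;
- the boundary lies on a single arc between the two sources;
- $\sqrt{\varepsilon_n}L_n\le1$.

By Lemma 3.5, both amplitudes then have arguments of bounded oscillation in $B_{L_n}$, uniformly in $n$. All discs below are tacitly contained in $B_{L_n/10}$.

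By Lemmas 3.4 and 3.2, $F_n$ and $G_n$ are locally bounded. We call a subsequential limit $(F,G)$ a *limit pair*. These functions are null on $H$. In the deep region their amplitudes have no zeros, have bounded argument, and satisfy the conclusion of Lemma 3.4.

### 3.4 A random walk

Fix $n$ and write $G=G_n$. Since $\lambda_G$ has no zeros, $G$ takes both strict signs around each black triangle that has three neighbors in $D$. The same holds around each interior vertex. Indeed, the image of the corresponding V-face is cut out by the three lines (3.4), whose normals positively span the plane. It would contain $0$ if the three values of $G$ were all nonnegative or all nonpositive. By (3.6), $G$ is nonzero on the outer cycle and alternates in sign there, except across $b_0$.

We define a walk on the vertices, absorbed at $\partial D$.

- Suppose $G\ne0$ around an interior vertex $x$. Exactly two white triangles $w',w''$ at $x$ have the same sign. They border one black triangle along edges $xx'$ and $xx''$. The walk jumps to $x'$ and $x''$ with probabilities in the ratio $G(w''):G(w')$.
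- If $G(w)=0$, contract $w$ to a single state. The six white triangles touching $w$ alternate in sign. Let $y_j$ be the far vertex of the black triangle $w+e_j$. Let $w^{(j)}$ be the white triangle along the edge of $w+e_j$ that is directed towards $y_j$. The three values $G(w^{(j)})$ have the same sign. The walk jumps to $y_j$ with probability proportional to $1/G(w^{(j)})$.

A function $\varphi$ that is constant along the boundary, in a region away from $b_0$, is harmonic for this walk if and only if $\varphi=\int FG$ for a null function $F$. To see this, define $F(b)$ as the increment of $\varphi$ divided by $G(w)$ on an edge of $b$ where $G(w)\neq0$. This is automatically consistent if $b$ has a boundary edge or a neighbor where $G=0$. Otherwise $b$ has exactly one corner between white triangles of equal sign. This corner is an interior vertex, and consistency is harmonicity at that corner. Finally, $KF(w)=0$ is automatic if $G(w)\ne0$, and is harmonicity at the contracted state if $G(w)=0$. The same computation shows that $\int FG$ is harmonic at interior vertices whatever its boundary values.

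The walk is absorbed almost surely. Indeed, the harmonic functions $\int\operatorname{Re}(\alpha F_0)\,G$, $\alpha\in\mathbb C$, would be constant on a recurrent class, whereas every possible jump changes one of them. So the maximum principle holds. The function $\psi_n=\int F_nG_n$ takes only two values on $\partial D$, one of them zero. After changing the sign of $F_n$ we may therefore assume $\psi_n\ge0$.

**Lemma 3.6.** *Let $\rho\le t(x)/2$. The exit point from $B(x,\rho)$ of the walk started at $x$, rescaled to the unit disc, converges in law to the uniform distribution on the circle as $\rho\to\infty$, uniformly in $x$ and $n$.*

*Proof.* Along a subsequence the law converges to some $\chi$. Also, the normalized amplitude of $G$ converges to a zero-free holomorphic function $g$ near the closed disc. For $\xi\in\mathbb C$, the amplitude of $\operatorname{Re}(\alpha\Phi_{\xi/\rho,0})$ converges, after normalization, to $\alpha e^{\xi z}$. Optional stopping and (3.5) give
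$$\int\Big(\int_0^ze^{\xi v}g(v)\,dv\Big)d\chi(z)=0.$$
Differentiating in $\xi$ replaces $e^{\xi v}$ by any polynomial. Approximating $v^{l-1}/g(v)$ by polynomials gives $\int z^l\,d\chi=0$ for all $l\ge1$. ∎

Applying the lemma repeatedly, we can *steer* the walk. It follows any prescribed tube in the deep region with probability bounded below, provided that the width exceeds a fixed constant and the ratio of length to width is bounded.

**Lemma 3.7.** *The walk started at $x$ leaves $B(x,\ell)$ before absorption with probability at most $C\big((1+t_+(x))/\ell\big)^{1/2}$.*

*Proof.* Fix a large constant $M_1$, and a much larger constant $M_2$.

*Step 1: fences.* For $z\in\mathbb R$, let $f(x)$ be the probability of absorption before leaving $B(z,M_2)$. We claim that $f\ge\delta$ at some vertex of this disc with $t\ge4M_1$, where $\delta>0$ is a constant.

Suppose not, and write $f=1+\int FG$. By Lemma 3.4, the quantities $\max_{w\sim b}|G(w)|$ for deep $b$ in the disc are comparable to a single number $g$. So $|F|\le C\delta/g$ at depth at least $5M_1$. By Lemma 3.2, $|G|\le Cg$ and $|F|\le C\delta/g$ on $B(z,6M_1)$. Then $f$ varies by at most $C\delta$ between depth $5M_1$ and the boundary, where $f=1$. This is false for small $\delta$.

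By the maximum principle, the set $\{f\ge\delta\}$ contains a path from depth $4M_1$ to $\partial H$ inside the disc. We call this path a fence. It extends to $\{t=-C\}$ by a short curve outside the interior of $H$. A trajectory in $\{t\le4M_1\}$ therefore cannot pass the fence without hitting it or being absorbed.

*Step 2: the boundary layer.* Let $t(x)<M_1$, and take fences at $\operatorname{Re}x\pm2M_2$. Run the walk until it is absorbed, hits a fence, or reaches depth $M_1$. In the last case, steer it sideways within $\{t\le4M_1\}$ until it hits a fence. We conclude that, with probability at least $c$, the walk is absorbed before leaving $B(x,5M_2)$.

*Step 3: summation.* Run the walk in stages. From a vertex $x$ with $t(x)\ge M_1$, a stage lasts until the walk leaves $B(x,t(x)/2)$. By Lemma 3.6 and strict concavity, such a stage multiplies the mean of $\sqrt t$ by at most $1-c$. From any other vertex, a stage lasts until the walk is absorbed or leaves $B(x,5M_2)$.

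Let $V=\Lambda+\sqrt{t_+}$ before absorption and $V=0$ afterwards, with $\Lambda$ a large constant. In each stage the mean of $V$ drops by at least $c\sqrt{r}$, where $r$ is the radius of the stage. Hence
$$\mathbb E\Big(\sum r\Big)^{1/2}\le\mathbb E\sum\sqrt r\le CV(x),$$
where the sums run over the stages begun before the walk leaves $B(x,\ell)$. Markov's inequality finishes the proof. ∎

Let $(F,G)$ be a limit pair and $\tilde F$ any null function on $H$. We apply Lemma 3.7 to $\int\tilde FG_n$ and let $n\to\infty$. For $\varphi=\int\tilde FG$ this gives
$$|\varphi(x)|\le C\Big(\frac{1+t_+(x)}{\ell}\Big)^{1/2}\max_{B(x,2\ell)}|\varphi|.\tag{3.9}$$
In particular, if $\varphi$ is bounded then $\varphi=0$. In that case $\tilde F$ vanishes in the deep region, and by Lemma 3.2 it vanishes everywhere.

### 3.5 Proof of Proposition 3.1

We first show that the far boundary leaves no trace in a limit pair.

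**Lemma 3.8.** *Let $(F,G)$ and $(F',G')$ be limit pairs, possibly arising from different sequences of flat regions. Then $F'$ is a multiple of $F$, and $G'$ is a multiple of $G$.*

*Proof.* *Step 1: scaling limits.* Let $\psi=\int FG$ and $\mathcal N(r)=\frac r2|\lambda_F(ir)\lambda_G(ir)|$. Put $\mathcal N^*=\mathcal N(r)+|\psi(ir)|$, and fix $Q\ge1$. Chaining Lemma 3.4, and using Lemma 3.2 in the boundary layer, gives
$$|\psi(x)|\le C_Q\,\mathcal N^*\Big(\frac{r}{1+t_+(x)}\Big)^{C}\quad\text{on }B_{2Qr}.$$

By (3.9), every vertex $x$ has a vertex $x'$ within distance $C(1+t_+(x))$ such that $|\psi(x')|\ge2|\psi(x)|$. Start from a point of $B_{Qr}$ where $|\psi|\ge\Lambda\mathcal N^*$, and iterate. By the last display, the $l$-th step has length at most $C_Q'\,r(2^l\Lambda)^{-1/C}$. For large $\Lambda$ the sequence stays in the finite set $B_{2Qr}$ forever, which is absurd. So $\psi=O(\mathcal N^*)$ on $B_{Qr}$.

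By (3.5) and (3.9), $\psi(rz)/\mathcal N^*$ converges along subsequences, uniformly on bounded sets, to a harmonic function that vanishes on $\mathbb R$. If $\mathcal N(r)/\mathcal N^*\to0$, this limit would be a nonzero constant. So we may normalize by $\mathcal N(r)$ instead. The limit is then $\operatorname{Re}\int_0^zg_{FG}$, where $g_{FG}$ is the product of the normalized limits of the two amplitudes. By reflection, $g_{FG}$ is entire and purely imaginary on $\mathbb R$. All of this applies equally to the pairs $(F',G')$, $(F',G)$ and $(F,G')$.

*Step 2: the limits are linear.* Since $\psi\ge0$, its limit is a nonnegative harmonic function on the half-plane that vanishes on $\mathbb R$. So the limit is $\operatorname{Im}z$, and $g_{FG}$ is constant. The same holds for $g_{F'G'}$.

Now $g_{F'G}\,g_{FG'}=g_{FG}\,g_{F'G'}$. Hence $g_{F'G}$ is an entire function without zeros. Its argument is bounded, so it is constant. Put $\psi'=\int F'G$. We have shown that, as $r\to\infty$,
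$$\frac{\psi(rz)}{\mathcal N(r)}\to\operatorname{Im}z,\qquad\frac{\mathcal N(2r)}{\mathcal N(r)}\to2,\qquad\max_{B_{2r}}|\psi'-\beta_r\psi|=o\big(|\beta_r|\mathcal N(r)\big),\tag{3.10}$$
for suitable real numbers $\beta_r\ne0$.

*Step 3: boundary Harnack.* Fix $x$. Let $q(r)$ be the upper limit, as $n\to\infty$, of the probability that the walk from $x$ leaves $B_r$ before absorption. Fix a small $\delta>0$ and let $r$ be large.

By optional stopping for $\psi_n\geq 0$ and (3.10), the walk leaves $B_r$ at depth at least $\delta r$ with limiting probability at most $2\psi(x)/(\delta\mathcal N(r))$. If it leaves at a smaller depth, then by Lemma 3.7 it goes on to leave $B_{2r}$ with probability at most $C\sqrt\delta\le\frac14$. Therefore
$$q(2r)\mathcal N(2r)\le 6\psi(x)/\delta+\tfrac34\,q(r)\mathcal N(r),$$
and $q(r)\mathcal N(r)$ is bounded along powers of two.

Optional stopping and (3.10) now give $|\psi'(x)-\beta_r\psi(x)|=o(|\beta_r|)$ along these $r$. Thus $\psi'/\beta_r\to\psi$ pointwise, so $\psi'$ is a multiple of $\psi$. As noted after (3.9), $F'$ is then a multiple of $F$. The claim for $G'$ is the mirror image. ∎

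Next we turn to $A_n=K^{-1}$ on $D_n$. Let $w$ be a deep white triangle, and put $t=t(w)$ and $\Gamma=|\lambda_{G_n}(w)G_0(w)|$. Cut $D_n$ vertically from $w$ down to the boundary. On the cut domain, let $\varphi_w=\int A_n(\cdot,w)\,G_n$, normalized to vanish on the boundary to the left of the cut. It jumps by $\pm G_n(w)=O(\Gamma)$ across the cut and across the boundary edge of $b_0$. So its boundary values are $O(\Gamma)$.

**Lemma 3.9.** *For large $n$ we have $|\varphi_w|\le C\Gamma\log t$ on all of $D_n$. Moreover, for $b$ at bounded distance from $w$,*
$$|A_n(b,w)-A_p(b,w)|\le Ct^{-c}\,|F_0(b)G_0(w)|.$$

*Proof.* Let $m$ be the maximum of $|\varphi_w|$ over the vertices next to the circle of radius $t/2$ around $w$. Define $\tilde\varphi=\int A_p(\cdot,w)\,G_n$ near $B(w,t/2)$, using the same cut and vanishing at a vertex of $w$. By (3.2) and Lemma 3.4, $|\tilde\varphi|\le C\Gamma\log t$. The difference $\varphi_w-\tilde\varphi$ is single valued and harmonic. Hence
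$$|\varphi_w|\le m+C\Gamma\log t\quad\text{on }B(w,t/2).\tag{3.11}$$

Start the walk outside $B(w,t/4)$, and stop it when it is absorbed or enters that disc. The value of $\varphi_w$, corrected by $G_n(w)$ times the net number of crossings of the cut, is a martingale.

The net number of crossings has bounded mean absolute value. Indeed, between two successive crossings in the same direction the walk must go around $w$, and so reach depth $t$. By steering and Lemma 3.7, from any point of the cut it is stopped before that with probability at least $c$. In the same way, from the circle of radius $t/2$ the walk is absorbed before entering $B(w,t/4)$ with probability at least $c$. With (3.11) we obtain
$$m\le(1-c)(m+C\Gamma\log t)+C\Gamma.$$
So $m\le C\Gamma\log t$, and the same martingale gives this bound on all of $D_n$.

Now let $C\le\rho\le t/8$. By steering, the walk started in $B(w,\rho)$ closes a loop around this disc before leaving $B(w,4\rho)$ with probability at least $c$. By the maximum principle, there is a path from $B(w,\rho)$ to the outer circle on which a given harmonic function is at least its maximum over $B(w,\rho)$. The loop meets this path. Hence the oscillation on $B(w,\rho)$ is at most $1-c$ times that on $B(w,4\rho)$.

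Iterating, $\varphi_w-\tilde\varphi$ has oscillation $O(\Gamma t^{-c}\log t)$ on bounded neighborhoods of $w$. Each $b$ there has a neighbor $w'$ with $|G_n(w')|\ge c\Gamma$, and the second estimate follows. ∎

*Proof of Proposition 3.1.* By Lemma 3.9, $A_n(b,w)$ is bounded in $n$ when $b$ and $w$ are both deep. Applying Lemma 3.2 in each variable extends this to all $b$ and $w$.

Let $A$ and $A'$ be subsequential limits, possibly for different sequences $X_n$. By Lemma 3.8 we may take their limit pairs to have the same $G$. For deep $w$, the function $(A-A')(\cdot,w)$ is null on $H$. By Lemma 3.9, $\int(A-A')(\cdot,w)\,G$ is bounded. So $A(\cdot,w)=A'(\cdot,w)$, by (3.9).

For each $b$, the null function $(A-A')(b,\cdot)$ now vanishes in the deep region. By Lemma 3.2 it vanishes everywhere. Thus $A=A'$. The determinantal formula gives convergence of the measures, and Lemma 3.9 gives the comparison with $\mu_p$. ∎

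### 3.6 Proofs of Theorems 2.2–2.4

From here on, $H$ and $D_n$ have their original meaning.

Flat regions converging to $H$ exist. To see this, take any height function of $H$. Truncate it from above and below by two bounded height functions of the plane, whose values are congruent to its own modulo one and which enclose its boundary values. This gives a tiling with bounded $h$, and its lozenges inside $B_R$ form a flat region. We define $\mu_{H,p}$ to be the limit in Proposition 3.1. As a local limit of uniform measures, it is Gibbs.

*Proof of Theorem 2.3.* Let $X_n$ be the union of the lozenges of the random tiling that are contained in $B_{R_n}$. Given $X_n$, its tiling is uniform. By assumption 1 and local convergence, $D_n\cap B_{R_n}$ coincides with $S_{R_n}$ outside the layer $|t(y)|\le CE(y)$. So on the event in assumption 2, the region $X_n$ is flat. The convergence in Proposition 3.1 is uniform over the possible flat regions $X_n$, since otherwise we could select a sequence that violates it. Averaging over $X_n$ proves the theorem. ∎

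*Proof of Theorem 2.2.* We check (2.1). Under $\mu_p$, the increment of $h$ over $\ell$ steps of a lattice line has mean absolute value $o(\ell)$. The local statistics of $\mu_{H,p}$ converge to those of $\mu_p$ uniformly as $t\to\infty$. Summing increments along a lattice line from the boundary gives $\mathbb E|h(x)|=o(t(x))+O(1)$. Since $h$ is Lipschitz, (2.1) follows.

Uniqueness is Theorem 2.3 with $D_n=H$. Any Gibbs measure that is absolutely continuous with respect to $\mu_{H,p}$ also satisfies (2.1), so $\mu_{H,p}$ is extremal. The remaining claims are contained in Proposition 3.1. ∎

*Proof of Theorem 2.4.* Move the origin to $v_N$, and let $t$ be the signed distance to the tangent line. By assumption 2, the tangential derivative of $u$ vanishes at $z_0$. Assumption 1 then gives
$$|t(y)|+|h(y)|\le C+C|y|^2/N$$
for boundary vertices within distance $cN$, once the heights are normalized near the origin. In particular $p$ is compatible with $H$.

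For fixed $\delta>0$, with probability tending to one, $\max_{B_{\delta N}}|h|\le\epsilon(\delta)\,\delta N$, where $\epsilon(\delta)\to0$ as $\delta\to0$. So Theorem 2.3 applies with $R_N=\delta_NN$, if $\delta_N\to0$ slowly enough. ∎

### 3.7 Proof of Proposition 2.7

By [BD, Theorem 2.7], for every $\gamma>0$ the process with kernel (2.2) is a local limit of the model of that paper with constant parameters. In that model the weight is unchanged by local rearrangements in the left half. So the limit is a Gibbs measure on $H_k$.

As in [BD, Proposition 2.11], let $s_1,s_2\to\infty$ with their difference fixed. For $l\ne0$ the contour can be moved to the unit circle, where
$$|1-\gamma z|<|1-\omega^l\gamma z|\qquad\text{for }|\arg z|<\pi/k.$$
By dominated convergence these terms tend to zero, uniformly in the position along the boundary.

The remaining terms form, up to conjugation, the incomplete beta kernel with endpoints $\gamma e^{\pm\pi i/k}$. This kernel describes $\mu_p$, where $\pi p_1,\pi p_2,\pi p_3$ are the angles of the triangle with vertices $0$, $1$ and $\gamma e^{\pi i/k}$ [OR, G2]. By the law of sines, $\gamma=\sin\pi p_2/\sin\pi p_3$. As in the proof of Theorem 2.2, the measure satisfies (2.1). It is therefore $\mu_{H_k,p}$. ∎
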